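\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Partial regularity for the Landau--Lifshitz--Gilbert equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Landau--Lifshitz--Gilbert equation
$$
\alpha u_t+u\times u_t=\Delta u+|Du|^2u
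$$
for maps from a domain of $\R^n$ into the unit sphere. For every $n\ge2$ and all data of finite energy, we construct a global weak solution which is smooth outside a closed set of locally finite $n$-dimensional parabolic Hausdorff measure. This was known for $n\le4$. The method also covers arbitrary closed target manifolds and doubly nonlinear flows with dry friction. It rests on two integral identities, a second derivative estimate on time slices which holds off a set carrying little energy, and a blow-up proof of energy decay.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The magnetization of a ferromagnet is modeled by a map $u$ into the unit sphere $S^2\subset\R^3$. When only the exchange energy is kept, it evolves by the Landau--Lifshitz--Gilbert equation \cite{Gilbert}
\begin{equation}\label{LLG}
\alpha u_t+u\times u_t=\Delta u+|Du|^2u,
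\end{equation}
where $\alpha>0$ is a damping constant. A friction term which is nonlinear in $u_t$ is sometimes added to account for hysteresis \cite{Visintin2}. Global weak solutions of \eqref{LLG} have long been available \cite{AloSoy,Visintin1}. Their regularity is harder to study than for the harmonic map heat flow, because the term $u\times u_t$ destroys both the Bochner inequality and the parabolic monotonicity formula. We show here that neither is needed, in any dimension.

We will treat a class of systems containing \eqref{LLG}. Let $U\subset\R^n$ be open, $n\ge2$, and let $N\subset\R^m$ be a smooth compact submanifold without boundary. Write $\Pi(p)$ for the orthogonal projection onto $T_pN$. Write $\II$ for the second fundamental form of $N$, with the sign for which $\Pi(u)\Delta u=\Delta u+\II(u)(Du,Du)$ for $N$-valued maps. We look for $u:U\times(0,\infty)\to N$ such that
\begin{equation}\label{main}
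A(u)u_t+\Pi(u)h=\Delta u+\II(u)(Du,Du),\qquad h\in\partial\psi(u_t).
\end{equation}
Here $A(p)$ is a linear map of $T_pN$ which depends smoothly on $p$, and $\psi:\R^m\to\R$ is convex. Our standing assumption is that for some $0<\lambda\le1\le\Lambda$,
\begin{equation}\label{Abounds}
A(p)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A(p)\xi|\le\Lambda|\xi|
\end{equation}
for $p\in N$ and $\xi\in T_pN$, and
\begin{equation}\label{psibounds}
0\le\psi(\xi)\le\Lambda|\xi|\qquad(\xi\in\R^m).
\end{equation}
No symmetry is required of $A$. Equation \eqref{LLG} is the case $N=S^2$, $A(p)\xi=\alpha\xi+p\times\xi$, $\psi\equiv0$. Dry friction corresponds to taking for $\psi$ a multiple of $|\xi|$.

Weak solutions and the parabolic Hausdorff measure $\cP^n$ are described in Definitions \ref{WeakDef} and \ref{HausDef} below. Our main result is the following.

\begin{mainthm}\label{mainThm}
Let $n\ge2$ and let $U\subset\R^n$ be open. If $\psi\not\equiv0$, assume that $U$ is bounded. Suppose $g\in H^1_\loc(U;N)$ and $E_0:=\frac12\int_U|Dg|^2dx<\infty$. Then there are a weak solution $u$ of \eqref{main} with data $g$ and a relatively closed set $\Sigma\subset U\times(0,\infty)$ with the following properties.
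\begin{enumerate}
\item[(i)] On $\cO:=(U\times(0,\infty))\setminus\Sigma$, the derivatives $u_t$ and $D^2u$ belong to $L^q_\loc$ for every $q<\infty$. In particular $u$ and $Du$ are locally H\"older continuous there. If $\psi\equiv0$, then $u\in C^\infty(\cO;N)$.
\item[(ii)] For $0\le t_1<t_2$ and $t>0$,
$$
\cP^n\big(\Sigma\cap(U\times(t_1,t_2))\big)\le C(t_2-t_1)E_0,\qquad
\mathcal H^{n-2}\big(\{x:(x,t)\in\Sigma\}\big)\le CE_0 .
$$
The constant $C$ depends only on $n$, $N$, $A$, $\lambda$ and $\Lambda$.
\end{enumerate}
\end{mainthm}

Some exceptional set is unavoidable, since smooth solutions of \eqref{LLG} can blow up in finite time \cite{DingWang}. The theorem also cannot hold for all weak solutions, since the everywhere discontinuous harmonic maps of Rivi\`ere \cite{Riviere} are time independent solutions of \eqref{LLG}. The bounds in (ii) are those known for the harmonic map heat flow, where $A=I$ and $\psi\equiv0$. In that case they are due to Chen and Struwe \cite{ChenStruwe} and Cheng \cite{Cheng}, and they depend on Struwe's monotonicity formula \cite{Struwe}.

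For \eqref{LLG}, partially regular solutions were constructed by Guo and Hong \cite{GuoHong} when $n=2$, by Melcher \cite{Melcher1} when $n=3$, and by Wang \cite{Wang} when $n\le4$. Moser \cite{Moser} (for $n\le4$) and Liu \cite{Liu} studied weak solutions which are assumed to satisfy stationarity conditions. For $n\ge5$, global smooth solutions are known for data which are small in a scale invariant norm \cite{Melcher2,LinLaiWang,GutLai}. To our knowledge, the existence of a partially regular solution with general data has remained open for every $n\ge5$. Theorem \ref{mainThm} settles this question. We consider only flat domains and interior regularity.

The dimension restriction has a simple origin. Moser, Melcher and Wang use an elliptic monotonicity formula on time slices, in which the error at scale $r$ is of size $r^{4-n}\int_{B_r}|u_t|^2dx$. For $n\le4$ this is controlled at all points and scales as soon as $u_t(\cdot,t)$ is small in $L^2$. For $n\ge5$ it is not, and even a well chosen slice may contain tiny concentrations of energy.

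Our strategy resembles that of Hynd's work \cite{Hynd} on the doubly nonlinear system $D\psi(v_t)=\Div DF(Dv)$, which has no monotonicity formula either. Hynd tests the system against $v_t$ and then reads it, at each fixed time, as an elliptic system with a square integrable right hand side. The resulting higher derivative bounds give compactness of blow-up sequences, and compactness gives decay of a local space-time energy. We borrow the form of his decay lemma as an alternative. We do not need his fractional time derivative estimates, because our energy involves one derivative fewer.

The new difficulty is that no $H^2$ estimate is available on a whole slice. We prove one outside a superlevel set of a Riesz potential of $|u_t|^2$, and we show that the energy on this set is superlinearly small. It therefore disappears in the blow-up. The outcome is Proposition \ref{Cacc}, a Caccioppoli inequality which holds in all dimensions and with no smallness hypothesis. The idea that a square integrable tension can pay for small concentrations, without parabolic monotonicity, has a precedent in Brakke's clearing out lemma for mean curvature flow \cite{Brakke}.

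%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two identities}

We will work with the penalization of Chen and Struwe \cite{ChenStruwe}. Let $d(p)$ be the distance from $p\in\R^m$ to $N$. Choose $d_0>0$ so that the nearest point projection $\pi$ is smooth on $\{d<3d_0\}$. Fix $W\in C^\infty(\R^m)$ such that $W=d^2$ on $\{d\le d_0\}$, $W\ge d_0^2$ elsewhere, and $W$ is constant on $\{d\ge2d_0\}$. Then $\sqrt W$ is bounded and Lipschitz, and $|DW|^2\le CW$. From now on $C$ denotes constants which depend only on $n,N,A,\lambda,\Lambda$, unless we say otherwise. They never depend on the parameter $\eps$ below.

We extend $A(p)$ by the identity on the normal space, compose with $\pi$, and interpolate with the identity matrix away from $N$. This gives a smooth Lipschitz map $A:\R^m\to\R^{m\times m}$ for which \eqref{Abounds} holds for all $p,\xi\in\R^m$. We also fix $\chi\in C_c^\infty(\{d<d_0\})$ with $\chi=1$ on $N$. Since $DW(p)=2(p-\pi(p))$ near $N$, the vector fields
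\begin{equation}\label{tangent}
X_a(p):=\chi(p)\Pi(\pi(p))a\quad(a\in\R^m)\qquad\text{satisfy}\qquad DW\cdot X_a\equiv0 .
\end{equation}

For $\eps>0$ and a map $u$ with values in $\R^m$, set
\begin{equation}\label{ef}
e:=\frac12|Du|^2+\frac{W(u)}{\eps^2},\qquad f:=\Delta u-\frac{DW(u)}{\eps^2}.
\end{equation}
The penalized system is
\begin{equation}\label{pen}
A(u)u_t+h=f,\qquad\text{where}\quad|h|\le\Lambda\quad\text{and}\quad h\cdot u_t\ge0.
\end{equation}
By \eqref{psibounds}, both conditions on $h$ hold when $h\in\partial\psi(u_t)$. We use the cylinders
$$
Q_r(z):=B_r(x)\times(t-r^2,t+r^2),\qquad z=(x,t).
$$
In this section all maps are smooth. The first identity results from multiplying $f$ by $\phi u_t$.

\begin{prop}\label{FirstProp}
For every map $u$ and every $\phi\in C_c^\infty(U\times(0,\infty))$,
\begin{equation}\label{first}
\frac{d}{dt}\int_U\phi e\,dx+\int_U\phi f\cdot u_t\,dx=\int_U\big(e\phi_t-u_t\cdot DuD\phi\big)dx .
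\end{equation}
\end{prop}

\begin{proof}
By \eqref{ef}, $e_t=\Div(u_t\cdot Du)-f\cdot u_t$. Multiply by $\phi$ and integrate by parts.
\end{proof}

\begin{cor}\label{EnergyCor}
If $u$ solves \eqref{pen} in $Q_{2r}(x,t)$, then
\begin{equation}\label{energy}
\sup_{|s-t|<r^2}\int_{B_r(x)}e(y,s)\,dy+\iint_{Q_r(x,t)}|u_t|^2\le\frac{C}{r^2}\iint_{Q_{2r}(x,t)}e .
\end{equation}
\end{cor}

\begin{proof}
Take $\phi=\eta^2$, where $\eta\in C_c^\infty(Q_{2r})$ equals $1$ on $Q_r$, $0\le\eta\le1$, and $|D\eta|^2+|\eta_t|\le Cr^{-2}$. We have $f\cdot u_t\ge\lambda|u_t|^2$ and $|u_t\cdot DuD\phi|\le\frac\lambda2\eta^2|u_t|^2+C|D\eta|^2e$. Now integrate \eqref{first} in time.
\end{proof}

The second identity concerns a fixed time. It is the usual Pohozaev identity, and its corollary is a version of the slice monotonicity formula used in \cite{Moser,Melcher1,Wang}. We write $u_\nu$ for the radial derivative with respect to the center $x$.

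\begin{prop}
For every map $u$ on $\overline{B_\rho(x)}$,
\begin{equation}\label{second}
\rho\int_{\partial B_\rho(x)}\big(e-|u_\nu|^2\big)=\int_{B_\rho(x)}\Big((n-2)e+\frac{2W(u)}{\eps^2}-|y-x|\,f\cdot u_\nu\Big)dy.
\end{equation}
\end{prop}

\begin{proof}
The tensor $T_{ij}=e\delta_{ij}-u_{y_i}\cdot u_{y_j}$ has trace $(n-2)e+2\eps^{-2}W(u)$, and $\sum_j\partial_{y_j}T_{ij}=-f\cdot u_{y_i}$. Apply the divergence theorem to $T(y-x)$.
\end{proof}

\begin{cor}
If $n\ge5$ and $0<r\le1$, then
\begin{equation}\label{mono}
r^{2-n}\int_{B_r(x)}e\,dy\le2\int_{B_1(x)}e\,dy+2\int_{B_1(x)}\frac{|f|^2}{\max\{r,|y-x|\}^{n-4}}\,dy .
\end{equation}
\end{cor}

\begin{proof}
Put $\Theta(\rho)=\rho^{2-n}\int_{B_\rho(x)}e$ and $\ell(y)=\max\{r,|y-x|\}$. By \eqref{second},
$$
\Theta'(\rho)\ge\rho^{2-n}\int_{\partial B_\rho}|u_\nu|^2-\rho^{1-n}\int_{B_\rho}|y-x||f||u_\nu| .
$$
Integrating over $(r,1)$, we obtain
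\begin{align*}
\Theta(r)+\int_{B_1\setminus B_r}\ell^{2-n}|u_\nu|^2
&\le\Theta(1)+\int_{B_1}\ell^{3-n}|f||u_\nu|\\
&\le\Theta(1)+\frac14\int_{B_1}\ell^{2-n}|u_\nu|^2+\int_{B_1}\ell^{4-n}|f|^2 .
\end{align*}
The part of the middle term coming from $B_r$ is at most $\frac12\Theta(r)$. The remaining part is absorbed by the integral on the left.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weak solutions}

\begin{defn}\label{WeakDef}
A map $u:U\times(0,\infty)\to N$ is a \emph{weak solution} of \eqref{main} if $Du\in L^\infty((0,\infty);L^2(U))$, $u_t\in L^2(U\times(0,\infty))$, and there is a measurable $h$ with $h\in\partial\psi(u_t)$ almost everywhere such that
\begin{equation}\label{weak}
\iint\Big(\big(A(u)u_t+\Pi(u)h\big)\cdot\phi+Du\cdot D\phi\Big)=\iint\II(u)(Du,Du)\cdot\phi
\end{equation}
for all $\phi\in C_c^\infty(U\times(0,\infty);\R^m)$. We say that $u$ has \emph{data} $g$ if $u(\cdot,t)-g$ belongs to $H_0^1(U;\R^m)$ for $t>0$ and tends to $0$ in $L^2(U)$ as $t\to0^+$.
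\end{defn}

By a \emph{penalized solution} we mean an $\R^m$-valued map with $u,Du,D^2u,u_t\in L^2_\loc$ which satisfies \eqref{pen} almost everywhere. Proposition \ref{FirstProp} holds for all smooth maps. By mollification it extends to all maps with this integrability, and such maps are continuous in time with values in $H^1_\loc$. Thus Corollary \ref{EnergyCor} applies to penalized solutions. The next statement is standard, and we prove it in Appendix \ref{App}.

\begin{prop}\label{Exist}
Under the hypotheses of Theorem \ref{mainThm}, for each $\eps>0$ there is a penalized solution on $U\times(0,\infty)$ with data $g$ such that $h\in\partial\psi(u_t)$ almost everywhere and
\begin{equation}\label{global}
\int_Ue(x,t)\,dx+\lambda\int_0^t\!\!\int_U|u_t|^2\le E_0\qquad(t>0).
\end{equation}
\end{prop}

Take such solutions $u_k$, with associated $h_k$ and $e_k$, for a sequence $\eps_k\to0$. After passing to a subsequence, \eqref{global} gives
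\begin{equation}\label{limits}
\begin{cases}
u_k\to u&\text{in }C([0,T];L^2_\loc(U))\text{ for all $T$, and almost everywhere},\\
\partial_tu_k\rightharpoonup u_t&\text{in }L^2(U\times(0,\infty)),\\
h_k\overset{*}{\rightharpoonup}h&\text{in }L^\infty(U\times(0,\infty)),\\
e_k\,dxdt\overset{*}{\rightharpoonup}\mu&\text{as Radon measures on }U\times(0,\infty).
\end{cases}
\end{equation}
The limit $u$ takes values in $N$, has the integrability required in Definition \ref{WeakDef}, and has data $g$. Moreover
\begin{equation}\label{mass}
\mu(U\times[t_1,t_2])\le(t_2-t_1)E_0\qquad(0<t_1\le t_2).
\end{equation}
This map $u$ will be the solution of Theorem \ref{mainThm}. To identify $h$ we use the familiar monotonicity argument for doubly nonlinear equations (see \cite{ColVis}).

\begin{lem}\label{Minty}
Let $V\subset\R^{n+1}$ be bounded and open, and let $\phi\ge0$ be bounded and measurable. Suppose that on $V$ we have $v_k\to v$ almost everywhere, $w_k\rightharpoonup w$ and $b_k\rightharpoonup b$ in $L^2$, and $b_k\in\partial\psi_k(w_k)$, where the $\psi_k$ are convex and converge uniformly to $\psi$. If
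$$
\limsup_{k\to\infty}\iint_V\phi\,(A(v_k)w_k+b_k)\cdot w_k\le\iint_V\phi\,(A(v)w+b)\cdot w,
$$
then $b\in\partial\psi(w)$ almost everywhere on $\{\phi>0\}$.
\end{lem}

\begin{proof}
Expanding $A(v_k)(w_k-w)\cdot(w_k-w)\ge0$ shows that $\liminf\iint\phi A(v_k)w_k\cdot w_k\ge\iint\phi A(v)w\cdot w$. Hence $\limsup\iint\phi\,b_k\cdot w_k\le\iint\phi\,b\cdot w$. For $\xi\in L^2(V)$ we have $\psi_k(\xi)\ge\psi_k(w_k)+b_k\cdot(\xi-w_k)$. Multiply by $\phi$, integrate, and use the weak lower semicontinuity of convex integrals. This gives $\iint\phi\,(\psi(\xi)-\psi(w)-b\cdot(\xi-w))\ge0$ for all $\xi$, which is the claim.
\end{proof}

\begin{prop}\label{LimitProp}
Suppose $V\subset\subset U\times(0,\infty)$ is open and
\begin{equation}\label{H2unif}
\limsup_{k\to\infty}\iint_V\big(|D^2u_k|^2+\eps_k^{-4}W(u_k)\big)<\infty .
\end{equation}
Then $D^2u\in L^2(V)$ and \eqref{main} holds almost everywhere in $V$.
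\end{prop}

\begin{proof}
The bound on $D^2u$ is immediate. By interpolation, $Du_k\to Du$ in $L^2_\loc(V)$, and so $e_k\to\frac12|Du|^2$ in $L^1_\loc(V)$. Multiply \eqref{pen} by $X_a(u_k)$, use \eqref{tangent}, and pass to the weak limit. Since $a$ is arbitrary, $\Pi(u)(A(u)u_t+h-\Delta u)=0$. As $u_t$ and $A(u)u_t$ are tangent to $N$, this is the equation in \eqref{main}.

Now let $\phi\in C_c^\infty(V)$ be nonnegative. We apply \eqref{first}, integrated in time, first to $u_k$ and then to $u$:
\begin{align*}
\lim_{k\to\infty}\iint\phi\,(A(u_k)\partial_tu_k+h_k)\cdot\partial_tu_k
&=\iint\Big(\frac12|Du|^2\phi_t-u_t\cdot DuD\phi\Big)\\
&=\iint\phi\,\Delta u\cdot u_t=\iint\phi\,(A(u)u_t+h)\cdot u_t .
\end{align*}
Lemma \ref{Minty} yields $h\in\partial\psi(u_t)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates on time slices}

Time plays no role in this section. We fix $\eps>0$ and an arbitrary map $u\in H^2(B_3;\R^m)$, define $e$ and $f$ by \eqref{ef}, and put
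$$
\cE:=\int_{B_3}e\,dx,\qquad S:=\int_{B_3}\big(e+|f|^2\big)dx .
$$
Note that $\sqrt e\in H^1(B_3)$. We begin with an integrated Bochner inequality.

\begin{lem}\label{Bochner}
If $\zeta$ is Lipschitz with compact support in $B_3$, then
$$
\int\zeta^2\Big(|D^2u|^2+|D\sqrt e|^2+\frac{W(u)}{\eps^4}\Big)dx\le C\int\Big(\zeta^2(e^2+|f|^2)+|D\zeta|^2e\Big)dx .
$$
\end{lem}

\begin{proof}
We first record two inequalities which hold almost everywhere:
\begin{align}
\sum_iD^2W(u)(u_{x_i},u_{x_i})&\ge\big|D\sqrt{W(u)}\big|^2-C\sqrt{W(u)}\,|Du|^2,\label{W1}\\
\eps^{-2}\sqrt{W(u)}&\le C\big(|D^2u|+|f|+e\big).\label{W2}
\end{align}
Where $d(u)\le d_0$, \eqref{W1} follows from $D^2W=2(I-D\pi)=2(I-\Pi\circ\pi)+O(d)$ and the fact that $Dd$ is a unit normal vector. There $2\sqrt W=|DW|$, so \eqref{W2} follows from the definition of $f$. Where $d(u)>d_0$, both inequalities are consequences of $\sqrt W\ge d_0$.

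Next we multiply the definition of $f$ by $\Div(\zeta^2Du)$ and integrate by parts. This gives
\begin{multline*}
\int\zeta^2\Big(|D^2u|^2+\eps^{-2}\sum_iD^2W(u)(u_{x_i},u_{x_i})\Big)\\
\le C\int\Big(\zeta^2|f||D^2u|+|\zeta||D\zeta||Du|\big(|f|+|D^2u|\big)\Big).
\end{multline*}
By \eqref{W1} and \eqref{W2}, the term containing $W$ is at least
$$
\zeta^2\eps^{-2}\big|D\sqrt{W(u)}\big|^2-C\zeta^2\big(|D^2u|+|f|+e\big)e .
$$
Young's inequality now bounds $\int\zeta^2(|D^2u|^2+\eps^{-2}|D\sqrt{W(u)}|^2)$ by the desired right hand side. This quantity controls $\int\zeta^2|D\sqrt e|^2$. The bound on $\eps^{-4}W(u)$ follows by squaring \eqref{W2}.
\end{proof}

To absorb the term $e^2$ we use Hedberg's method \cite{Hedberg}. Let $\cM$ be the Hardy--Littlewood maximal operator. If $w\in H^1(\R^n)$, then for almost every $x$ and all $r>0$,
\begin{equation}\label{hedberg}
|w(x)|\le Cr\,\cM(|Dw|)(x)+\frac1{|B_r|}\int_{B_r(x)}|w|\,dy .
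\end{equation}
This follows by summing the Poincar\'e inequality over the balls $B_{2^{-j}r}(x)$. It is important that \eqref{hedberg} involves only balls centered at $x$. For this reason the next lemma requires small energy only around the points of a set $\{P<2\}$.

\begin{lem}\label{H2Lemma}
There is $\eta_0>0$, depending only on $n$ and $N$, with the following property. Let $P\ge0$ be Lipschitz on $B_3$. Assume that $\cE\le\eta_0$ and that
\begin{equation}\label{morrey}
r^{2-n}\int_{B_r(x)}e\,dy\le\eta_0\qquad\text{whenever }x\in B_2,\ P(x)<2,\ 0<r\le1 .
\end{equation}
Then there is a Lipschitz function $\zeta$ supported in $B_2$ such that $0\le\zeta\le1$, $\zeta=1$ on $B_1\cap\{P<1\}$, and
\begin{equation}\label{H2est}
\int\Big(\zeta^2|D^2u|^2+\zeta^2\frac{W(u)}{\eps^4}+|D\zeta|^2e\Big)dx\le CS',\qquad S':=S+\int_{B_2\cap\{P<2\}}|DP|^4dx .
\end{equation}
\end{lem}

\begin{proof}
1. For $1\le s<t\le2$ let $G_t=B_t\cap\{P<t\}$ and $\zeta=\omega(|x|)\omega(P(x))$, where $\omega$ equals $1$ on $[0,s]$, vanishes on $[t,\infty)$, and is affine in between. Then $\zeta=1$ on $G_s$ and $\zeta=0$ off $G_t$. Also
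\begin{equation}\label{cutoff}
\int|D\zeta|^2e\le\frac2{(t-s)^2}\int_{G_t}(1+|DP|^2)e\le\int_{G_t}e^2+\frac{CS'}{(t-s)^4}.
\end{equation}

2. Let $w=\zeta\sqrt e$, extended by zero. For $x\in G_t$, the average of $w$ over $B_r(x)$ is at most $C\sqrt{\eta_0}/r$. This follows from \eqref{morrey} when $r\le1$ and from $\cE\le\eta_0$ when $r>1$. Optimizing \eqref{hedberg} in $r$, we find $w^2\le C\sqrt{\eta_0}\,\cM(|Dw|)$ almost everywhere. The maximal theorem then gives
\begin{equation}\label{L4}
\int_{G_s}e^2\le\int w^4\le C\eta_0\int|D(\zeta\sqrt e)|^2 .
\end{equation}
In particular, $\int_{G_s}e^2$ is finite for every $s<2$.

3. We may assume $\eta_0\le1$. Combining \eqref{L4} with Lemma \ref{Bochner} and \eqref{cutoff}, we arrive at
$$
\int_{G_s}e^2\le C\eta_0\int_{G_t}e^2+\frac{CS'}{(t-s)^4}\qquad\Big(\frac32\le s<t\le\frac74\Big).
$$
Fix $\eta_0$ so that the coefficient $C\eta_0$ is at most $\frac12$. The standard iteration lemma \cite[Chapter V, Lemma 3.1]{Giaquinta} implies $\int_{G_{3/2}}e^2\le CS'$. Finally we take $s=1$ and $t=\frac32$. Then \eqref{H2est} follows from Lemma \ref{Bochner} and \eqref{cutoff}.
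\end{proof}

We come to the central estimate of the paper. Let $\beta:=1/(\max\{n,5\}-2)$.

\begin{prop}\label{Cacc}
For all $\eps>0$, $u\in H^2(B_3;\R^m)$ and $q\in\R^m$,
\begin{equation}\label{cacc}
\int_{B_{1/2}}e\,dx\le CS^{1/2}\|u-q\|_{L^2(B_3)}+C\cE^\beta S+C\min\{\eps^2S,\eps^{-2}\}.
\end{equation}
\end{prop}

\begin{proof}
1. We will take $n\ge5$ and prove \eqref{cacc} with $B_1$ in place of $B_{1/2}$. The case $n\le4$ then follows by regarding $u$ as a function of five variables. Both sides are continuous in $H^2(B_3)$, so we may suppose that $u$ is smooth on $\overline{B_3}$. Let $S_0>0$ be a small constant, to be fixed in the course of the proof. If $S\ge S_0$, then $\cE\le\cE^\beta S^{1-\beta}\le S_0^{-\beta}\cE^\beta S$ and we are done. So assume $S<S_0\le\eta_0/4$.

Define a measure $m$ and its Riesz potential $P$ by
$$
dm:=\frac8{\eta_0}|f|^2\,1_{B_3}\,dy,\qquad P(x):=\int\frac{dm(y)}{|x-y|^{n-4}} .
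$$
Then $m(\R^n)\le CS$. Since $m$ has a bounded density, $P\in W^{4,p}_\loc(\R^n)$ for all $p<\infty$. By \eqref{mono},
\begin{equation}\label{monoP}
r^{2-n}\int_{B_r(x)}e\le\frac{\eta_0}2+\frac{\eta_0}4\int\frac{dm(y)}{\max\{r,|x-y|\}^{n-4}}\qquad(x\in B_2,\ 0<r\le1).
\end{equation}
The last integral is at most $P(x)$, so \eqref{morrey} holds.

2. We claim that
\begin{equation}\label{capacity}
\int_{\{P<2\}}|DP|^4dx\le CS .
\end{equation}
This is an instance of the smooth truncation of potentials of Maz'ya and Adams (see \cite[Chapter 3]{AdaHed}), and it has a short direct proof. We have
$$
-\Delta P=2(n-4)\int\frac{dm(y)}{|x-y|^{n-2}}\ge0,\qquad\Delta^2P=c_nm
$$
with $c_n>0$. The Cauchy--Schwarz inequality gives $|DP|^2\le CP|\Delta P|$. Test the equation for $\Delta^2P$ with $1-\exp(-P)$. There are no boundary terms at infinity, because $D^jP=O(|x|^{4-n-j})$. Since $-\Delta P\ge0$,
$$
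c_nm(\R^n)\ge\int\Delta P\,\exp(-P)\big(\Delta P-|DP|^2\big)dx\ge\int\exp(-P)|\Delta P|^2dx .
$$
On $\{P<2\}$ we have $|DP|^4\le C\exp(-P)|\Delta P|^2$, and \eqref{capacity} follows.

3. Lemma \ref{H2Lemma} now provides $\zeta$ for which the left side of \eqref{H2est} is at most $CS$. Consequently
$$
\int\zeta^2|Du|^2=-\int(u-q)\cdot\big(\zeta^2\Delta u+2\zeta DuD\zeta\big)\le CS^{1/2}\|u-q\|_{L^2(B_3)} .
$$
As $W$ is bounded, we also have $\int\zeta^2\eps^{-2}W(u)\le C\min\{\eps^2S,\eps^{-2}\}$. It remains to estimate the energy on
$$
Z:=B_1\cap\{P\ge1\}.
$$

4. Take $S_0$ so small that $m(\R^n)\le\frac12$, and let $\kappa=1/(2n)$. For $r\in[0,1]$,
\begin{align}
\int\frac{dm(y)}{\max\{r,|x-y|\}^{n-4}}&=(n-4)\int_r^\infty\frac{m(B_\rho(x))}{\rho^{n-3}}\,d\rho\nonumber\\
&\le(n-4)\int_r^1\frac{m(B_\rho(x))}{\rho^{n-3}}\,d\rho+\frac12 .\label{layer}
\end{align}
Let $x\in Z$. Taking $r=0$, we see that $m(B_\rho(x))\ge\kappa\rho^{n-3}$ for some $\rho>0$. Let $r_x$ be the largest such $\rho$. Then $r_x\le CS^{1/(n-3)}$, and we decrease $S_0$ to ensure $5r_x\le1$. By the maximality of $r_x$, the right side of \eqref{layer} is at most $1$ when $r=5r_x$. So \eqref{monoP} gives
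$$
\int_{B_{5r_x}(x)}e\le Cr_x^{n-2}\le Cr_x\,m(B_{r_x}(x))\le CS^{\frac1{n-3}}\,m(B_{r_x}(x)).
$$
By Vitali's covering lemma, $Z$ is covered by countably many balls $B_{5r_x}(x)$ such that the balls $B_{r_x}(x)$ are disjoint. Hence
$$
\int_Ze\le CS^{\frac{n-2}{n-3}} .
$$
Of course $\int_Ze\le\cE$ as well. Since $1-\beta=\frac{n-3}{n-2}$, the geometric mean of these two bounds with weights $1-\beta$ and $\beta$ is $C\cE^\beta S$. Together with part 3, this proves the proposition.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Partial regularity}

We are ready to prove Theorem \ref{mainThm}. We first derive a decay property of penalized solutions from Proposition \ref{Cacc}. We then iterate it to obtain a regularity criterion for the limit $u$ in \eqref{limits}. Last, we measure the set on which the criterion fails.

The local space-time energy of a penalized solution is
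$$
E(z,r):=\frac1{r^n}\iint_{Q_r(z)}e .
$$
We will often use the trivial bound $E(z,\rho)\le(r/\rho)^nE(z,r)$ for $\rho\le r$.

\begin{lem}\label{Decay}
There are $\vartheta\in(0,\frac14)$ and $L\ge1$, depending only on $n,N,A,\lambda,\Lambda$, such that the following holds. If a penalized solution on $Q_r(z)$ satisfies $E(z,r)\le1/L$, then at least one of these statements is true:
\begin{enumerate}
\item[(a)] $E(z,\vartheta r)\le\vartheta E(z,r)$;
\item[(b)] $E(z,r)\le Lr^4$;
\item[(c)] $r\le L\eps$ and $E(z,r)\le L(r/\eps)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
1. We will choose $\vartheta$ at the end. Suppose that the assertion fails for $L=k$, for each $k\in\mathbb N$. Rescale the $k$th counterexample parabolically to $Q_1=Q_1(0,0)$. This replaces $\eps$ by $\eps/r$ and $h$ by $r^2h$. We obtain penalized solutions $w_k$ on $Q_1$, whose parameters and associated quantities we denote in this proof by $\eps_k,h_k,e_k,f_k$. They satisfy
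\begin{equation}\label{contra}
0<\delta_k^2:=\iint_{Q_1}e_k\to0,\qquad\iint_{Q_\vartheta}e_k>\vartheta^{n+1}\delta_k^2,\qquad\|h_k\|_{L^\infty}=o(\delta_k).
\end{equation}
The last property comes from the failure of (b). Since (c) fails too, we may assume after passing to a subsequence that
\begin{equation}\label{cases}
\eps_k\to0\qquad\text{or}\qquad\eps_k^{-2}=o(\delta_k^2).
\end{equation}
Corollary \ref{EnergyCor} gives
\begin{equation}\label{bb}
\sup_{|t|<1/4}\int_{B_{1/2}}e_k\,dx+\iint_{Q_{1/2}}|\partial_tw_k|^2\le C\delta_k^2 .
\end{equation}

Let $p_k$ be the average of $w_k$ over $Q_{1/2}$. By Poincar\'e's inequality, $\|w_k-p_k\|_{L^2(Q_{1/2})}\le C\delta_k$. In the first case of \eqref{cases} we have $\iint W(w_k)\le\eps_k^2\delta_k^2$, and $\sqrt W$ is Lipschitz, so $d(p_k)\le C\delta_k$. In that case we replace $p_k$ by $\pi(p_k)$. In both cases the maps
$$
v_k:=\frac{w_k-p_k}{\delta_k}
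$$
satisfy $\|v_k\|_{H^1(Q_{1/2})}\le C$. Along a subsequence, $v_k$ converges to some $v$ weakly in $H^1(Q_{1/2})$, strongly in $L^2(Q_{1/2})$ and almost everywhere. We may also assume that $A(p_k)\to A_\infty$, so that $A(w_k)\to A_\infty$ boundedly and almost everywhere. Finally, we may assume that $\delta_k^{-2}e_k\,dxdt$ converges weakly$^*$ to a measure $\sigma$ on $Q_1$, with $\sigma(Q_1)\le1$.

2. We claim that
\begin{equation}\label{linear}
A_\infty v_t=\Delta v\quad\text{in }Q_{1/2}.
\end{equation}
In the second case of \eqref{cases}, divide \eqref{pen} by $\delta_k$. The terms $h_k/\delta_k$ and $\eps_k^{-2}DW(w_k)/\delta_k$ tend to zero uniformly, and \eqref{linear} follows.

In the first case we may assume $p_k\to p\in N$, so that $A_\infty=A(p)$. The functions $\delta_k^{-1}\sqrt{W(w_k)}$ tend to zero in $L^2$. They also tend to $|v-\Pi(p)v|$ almost everywhere, because $p_k\in N$. Thus $v$ takes values in $T_pN$. Now test \eqref{pen} with $\delta_k^{-1}\phi X_a(w_k)$, where $\phi\in C_c^\infty(Q_{1/2})$. The penalty term drops out by \eqref{tangent}, and we are left with
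\begin{multline*}
\iint\Big(\phi\,A(w_k)\partial_tv_k+Dv_kD\phi\Big)\cdot X_a(w_k)\\
=-\frac1{\delta_k}\iint\phi\Big(h_k\cdot X_a(w_k)+Dw_k\cdot DX_a(w_k)Dw_k\Big).
\end{multline*}
The right side tends to zero by \eqref{contra}. Therefore $\Pi(p)(A(p)v_t-\Delta v)=0$. This is \eqref{linear}, since $A(p)$ preserves $T_pN$.

The system \eqref{linear} has constant coefficients, and $A_\infty^{-1}\xi\cdot\xi\ge\lambda\Lambda^{-2}|\xi|^2$. The usual energy estimates, applied to the derivatives of $v$, show that $v$ is smooth with $|Dv|+|v_t|\le C$ on $Q_{1/4}$. Hence
\begin{equation}\label{vdecay}
\iint_{Q_{3\rho}}|v-v(0,0)|^2\le C\rho^{n+4}\qquad\Big(0<\rho\le\frac1{14}\Big).
\end{equation}

3. Fix $\rho\le\frac1{14}$. Set $q_k=p_k+\delta_kv(0,0)$ and
$$
S_k(t):=\int_{B_{3\rho}}\big(e_k+\rho^2|f_k|^2\big)dx .
$$
For almost every $t$ we may apply Proposition \ref{Cacc} to $x\mapsto w_k(\rho x,t)$, with parameter $\eps_k/\rho$. In view of \eqref{bb}, for $|t|<9\rho^2$ the result is
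\begin{align*}
\int_{B_{\rho/2}}e_k\,dx\le{}&\frac C\rho S_k(t)^{1/2}\|w_k(\cdot,t)-q_k\|_{L^2(B_{3\rho})}\\
&+C\big(\rho^{2-n}\delta_k^2\big)^\beta S_k(t)+C\min\Big\{\frac{\eps_k^2}{\rho^2}S_k(t),\frac{\rho^n}{\eps_k^2}\Big\}.
\end{align*}
Since $|f_k|\le\Lambda|\partial_tw_k|+|h_k|$, Corollary \ref{EnergyCor} on $Q_{6\rho}$ and \eqref{contra} imply
$$
\limsup_{k\to\infty}\frac1{\delta_k^2}\int_{-9\rho^2}^{9\rho^2}S_k(t)\,dt\le C\sigma(Q_{7\rho}).
$$
Integrate the previous inequality in time, divide by $\delta_k^2$, and let $k\to\infty$. The second term on the right disappears because $\delta_k\to0$. The third disappears in either case of \eqref{cases}. By the Cauchy--Schwarz inequality and \eqref{vdecay},
$$
\sigma(Q_{\rho/2})\le C\sigma(Q_{7\rho})^{1/2}\rho^{(n+2)/2}.
$$

4. In terms of $a(R):=R^{-n-2}\sigma(Q_R)$, we have shown that $a(R/14)\le Ca(R)^{1/2}$ for $R\le\frac12$. Also $a(\frac12)\le2^{n+2}$. By iteration,
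$$
\sigma(Q_R)\le C_*R^{n+2}\qquad\Big(0<R\le\frac12\Big),
$$
where $C_*$ depends neither on $\vartheta$ nor on the sequence. Choose $\vartheta\in(0,\frac14)$ with $C_*(2\vartheta)^{n+2}<\vartheta^{n+1}$. Then $\sigma(\overline{Q_\vartheta})<\vartheta^{n+1}$, which contradicts \eqref{contra}.
\end{proof}

We fix $\vartheta$ and $L$ as in the lemma, and define $r_0\in(0,1)$ by $r_0^4=\vartheta^{n+1}L^{-2}$.

\begin{cor}\label{Iterate}
Suppose a penalized solution on $Q_r(z)$ satisfies $E(z,r)\le1/L$, where $\eps\le r\le r_0$. Then
\begin{equation}\label{above}
E(z,\rho)\le C\rho/r\qquad(\eps\le\rho\le r).
\end{equation}
Moreover, for each $\eta\in(0,1/L]$ there is $c\in(0,1)$, independent of the solution and of $r$ and $\eps$, such that if $\eps\le cr$, then
\begin{equation}\label{below}
E(z,\rho)\le\eta\qquad(0<\rho\le cr).
\end{equation}
\end{cor}

\begin{proof}
Let $\rho_j=\vartheta^jr$, and let $J$ be the first index with $\rho_J\le L\eps$. We claim that $E(z,\rho_j)\le\vartheta^j/L$ for $j\le J$. If this holds for some $j<J$, then (c) is excluded at scale $\rho_j$. So
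$$
E(z,\rho_{j+1})\le\max\big\{\vartheta E(z,\rho_j),\ \vartheta^{-n}L\rho_j^4\big\}\le\vartheta^{j+1}/L
$$
by the choice of $r_0$. This proves the claim. For each $\rho\in[\eps,r]$ there is $j\le J$ with $\rho\le\rho_j\le\max\{L,\vartheta^{-1}\}\rho$, and \eqref{above} follows.

Next choose $\kappa\in(0,1)$ with $\vartheta^{-n}L\kappa^2\le\eta$. For $\vartheta\kappa\eps\le\rho\le cr$, \eqref{above} and the trivial bound give $E(z,\rho)\le C(\vartheta\kappa)^{-n}c$. This is at most $\eta$ if $c$ is small. Suppose now that $\rho\le\kappa\eps$ and $E(z,\rho)\le\eta$. If (a) holds at scale $\rho$, then $E(z,\vartheta\rho)\le\eta$. If (b) or (c) holds, then $E(z,\rho)\le L\kappa^2$, and again $E(z,\vartheta\rho)\le\eta$. Induction gives \eqref{below}.
\end{proof}

We return to the sequence $u_k$ and the limits $u$, $h$, $\mu$ of \eqref{limits}. We will use the interior theory of linear parabolic systems in the following form \cite{Solonnikov,LSU}. Let $M$ be a continuous matrix function with positive definite symmetric part, and let $v,Dv,D^2v,v_t\in L^2_\loc$. If $v_t-M\Delta v\in L^q_\loc$ with $2\le q<\infty$, then $v_t,D^2v\in L^q_\loc$. If $M$ and $v_t-M\Delta v$ belong locally to a parabolic H\"older class of noninteger order, then so do $v_t$ and $D^2v$.

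Put $\delta:=2^{-n}/L$. Call a radius $r$ \emph{admissible} at $z$ if $r\le r_0$ and $\overline{Q_r(z)}\subset U\times(0,\infty)$.

\begin{cor}\label{Criterion}
Suppose $\mu(\overline{Q_r(z)})<\delta r^n$ for some radius $r$ which is admissible at $z$. Then
\begin{equation}\label{mudecay}
\mu(Q_\rho(z'))\le C\rho^{n+1}/r\qquad\big(z'\in Q_{r/2}(z),\ 0<\rho\le r/2\big).
\end{equation}
In a neighborhood of $z$, the map $u$ satisfies \eqref{main} almost everywhere and has the regularity stated in Theorem \ref{mainThm}(i).
\end{cor}

\begin{proof}
1. Let $E_k$ denote the local energy of $u_k$. For large $k$ we have $E_k(z,r)\le\delta$. Hence $E_k(z',r/2)\le1/L$ for every $z'=(x',t')\in Q_{r/2}(z)$, and Corollary \ref{Iterate} applies at each such point. Letting $k\to\infty$ in \eqref{above} gives \eqref{mudecay}. Combining \eqref{above} with \eqref{energy}, we also find
\begin{equation}\label{udecay}
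\sup_{|s-t'|<\rho^2}\int_{B_\rho(x')}|Du(y,s)|^2dy+\iint_{Q_\rho(z')}|u_t|^2\le\frac Cr\rho^{n-1}\qquad(0<\rho\le r/4).
\end{equation}
By Poincar\'e's inequality, the mean square oscillation of $u$ on $Q_\rho(z')$ is at most $C\rho/r$. Campanato's criterion \cite{DaPrato} shows that $u$ is H\"older continuous near $z$.

2. Apply \eqref{below} with a sufficiently small $\eta$, and then \eqref{energy}. We obtain $\rho_1\in(0,r/12)$ such that for all large $k$,
$$
\rho^{2-n}\int_{B_\rho(x')}e_k(y,t')\,dy\le3^{2-n}\eta_0\qquad\big((x',t')\in Q_{r/2}(z),\ 0<\rho\le3\rho_1\big).
$$
Write $z=(x,t)$. For almost every $t'$ with $|t'-t|<\rho_1^2$, the map $y\mapsto u_k(x+\rho_1y,t')$ satisfies the hypotheses of Lemma \ref{H2Lemma} with $P\equiv0$. Integrating \eqref{H2est} in time and using \eqref{global}, we get \eqref{H2unif} on $V=Q_{\rho_1}(z)$. By Proposition \ref{LimitProp}, $D^2u\in L^2(V)$ and \eqref{main} holds almost everywhere in $V$. We rewrite it as
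\begin{equation}\label{solved}
u_t-A(u)^{-1}\Delta u=A(u)^{-1}\big(\II(u)(Du,Du)-\Pi(u)h\big).
\end{equation}

3. In this part the constants may depend on $r$, $q$ and the cutoff function. Suppose $D^2u\in L^q_\loc(V)$ for some $q\ge2$. Since $u$ is bounded, $Du\in L^q_\loc(V)$ as well. Let $\phi\in C_c^\infty(V)$ and $w=\phi\,Du(\cdot,s)$. By \eqref{udecay}, the average of $|w|$ over any ball of radius $\rho$ is at most $C\rho^{-1/2}$, uniformly in $s$. Optimizing \eqref{hedberg} gives $|w|^3\le C\cM(|Dw|)$. The maximal theorem and an integration in $s$ show that $Du\in L^{3q}_\loc(V)$.

The right side of \eqref{solved} thus belongs to $L^{3q/2}_\loc(V)$, and so do $u_t$ and $D^2u$. Starting from $q=2$, we reach every finite exponent. By the parabolic Sobolev embedding, $Du$ is locally H\"older continuous in $V$. If $\psi\equiv0$, then $h=0$, and repeated use of the Schauder estimates in \eqref{solved} shows that $u$ is smooth.
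\end{proof}

It remains to estimate the set where this criterion fails and to verify the equation across it.

\begin{defn}\label{HausDef}
The $n$-dimensional \emph{parabolic Hausdorff measure} of $G\subset\R^n\times\R$ is
$$
\cP^n(G):=\lim_{\tau\to0^+}\inf\Big\{\sum_ir_i^n:\ G\subset\bigcup_iQ_{r_i}(z_i),\ r_i\le\tau\Big\}.
$$
\end{defn}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Define
$$
\Sigma:=\big\{z\in U\times(0,\infty):\ \mu(\overline{Q_r(z)})\ge\delta r^n\text{ for every radius $r$ admissible at $z$}\big\}.
$$
By \eqref{mudecay}, the complement $\cO$ of $\Sigma$ is open. By Corollary \ref{Criterion}, assertion (i) holds and \eqref{main} is satisfied almost everywhere in $\cO$.

Let $K\subset U\times[t_1,t_2]$ be compact, where $0<t_1\le t_2$, and let $r$ be small. Choose a maximal family of disjoint cylinders $\overline{Q_r(z_1)},\dots,\overline{Q_r(z_I)}$ with centers in $\Sigma\cap K$. The open cylinders $Q_{3r}(z_i)$ cover $\Sigma\cap K$. By \eqref{mass},
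\begin{equation}\label{count}
I\,\delta r^n\le(t_2-t_1+2r^2)E_0 .
\end{equation}
Letting $r\to0$ gives $\cP^n(\Sigma\cap K)\le C(t_2-t_1)E_0$. When $t_1=t_2=t$, \eqref{count} reads $Ir^{n-2}\le CE_0$, which bounds the $\mathcal H^{n-2}$ measure of $\Sigma\cap K$. Exhausting by compact sets, we obtain (ii). In particular $\Sigma$ has Lebesgue measure zero, so $h\in\partial\psi(u_t)$ almost everywhere in $U\times(0,\infty)$.

We finish by checking \eqref{weak}, following \cite{ChenStruwe}. Let $K$ be the support of $\phi$, and let $V_r$ be the union of the cylinders $Q_{6r}(z_i)$. By \eqref{count}, $|V_r|\le C_Kr^2$. Choose a Lipschitz function $\zeta_r$ with values in $[0,1]$ which vanishes on each $Q_{3r}(z_i)$, equals $1$ outside $V_r$, and satisfies $|D\zeta_r|\le C/r$. For instance, one can take the minimum of the cutoffs of the individual cylinders. The function $\zeta_r\phi$ has compact support in $\cO$, so \eqref{weak} holds with $\zeta_r\phi$ in place of $\phi$. Now
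$$
\iint|Du||D\zeta_r||\phi|\le C\|\phi\|_{L^\infty}\frac{|V_r|^{1/2}}r\|Du\|_{L^2(V_r)}\longrightarrow0
$$
as $r\to0$. All the other terms converge, because their integrands are dominated by fixed integrable functions and $|V_r|\to0$. Therefore \eqref{weak} holds for $\phi$, and $u$ is a weak solution with data $g$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The penalized Dirichlet problem}\label{App}

Here we construct the approximate solutions by Galerkin's method. The parameter $\eps$ is fixed, and we write $\cE_\eps(v)=\int_U(\frac12|Dv|^2+\eps^{-2}W(v))\,dx$. Note that $\cE_\eps(g)=E_0$.

\begin{proof}[Proof of Proposition \ref{Exist}]
1. Choose $\xi_1,\xi_2,\ldots\in C_c^\infty(U;\R^m)$ which are orthonormal in $L^2$ and span a dense subspace of $H_0^1(U;\R^m)$. Let
$$
\psi_j(a):=\min_{b\in\R^m}\Big\{\psi(b)+\frac j2|a-b|^2\Big\}.
$$
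The functions $\psi_j$ are convex and $C^{1,1}$, and they converge uniformly to $\psi$. They satisfy $|D\psi_j|\le\Lambda$ and $D\psi_j(a)\cdot a\ge0$. We seek $v_j=g+\sum_{i\le j}c_i(t)\xi_i$ with $c(0)=0$ such that, with $b_j:=D\psi_j(\partial_tv_j)$,
\begin{equation}\label{galerkin}
\int_U\Big(\big(A(v_j)\partial_tv_j+b_j+\eps^{-2}DW(v_j)\big)\cdot\xi_i+Dv_j\cdot D\xi_i\Big)dx=0\qquad(i\le j).
\end{equation}
The left side is strongly monotone and Lipschitz in $\dot c$, and locally Lipschitz in $c$. So \eqref{galerkin} determines $\dot c$ as a locally Lipschitz function of $c$, and there is a local solution. Multiplying by $\dot c_i$ and summing gives
\begin{equation}\label{galenergy}
\cE_\eps(v_j(\cdot,t))+\int_0^t\!\!\int_U\big(A(v_j)\partial_tv_j+b_j\big)\cdot\partial_tv_j=E_0 .
\end{equation}
Hence the solution is global and $v_j$ satisfies \eqref{global}.

2. Along a subsequence and for every $T$, the maps $v_j-g$ converge to some $u-g$ weakly in $H^1(U\times(0,T))$, strongly in $C([0,T];L^2_\loc(U))$, and almost everywhere. Also $b_j\overset{*}{\rightharpoonup}h$ in $L^\infty$. The limit has data $g$, satisfies \eqref{global}, and solves $A(u)u_t+h=f$ in the sense of distributions. Thus $\Delta u\in L^2_\loc$, and $D^2u\in L^2_\loc$ by interior elliptic regularity. If $\psi\equiv0$, then $h=0$ and we are finished.

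3. Otherwise $U$ is bounded, and so $\Delta u\in L^2(U\times(0,T))$. Apply the chain rule for convex functionals \cite[Lemme 3.3]{Brezis} to the Dirichlet integral on $g+H_0^1(U;\R^m)$. It shows that
$$
\cE_\eps(u(\cdot,T))+\int_0^T\!\!\int_U\big(A(u)u_t+h\big)\cdot u_t=E_0 .
$$
We compare this with \eqref{galenergy} and use $\cE_\eps(u(\cdot,T))\le\liminf\cE_\eps(v_j(\cdot,T))$. The hypothesis of Lemma \ref{Minty} follows, with $V=U\times(0,T)$ and $\phi\equiv1$. We conclude that $h\in\partial\psi(u_t)$ almost everywhere.
\end{proof}

\end{document}
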